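\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\KK}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\MM}{\mathbb M}
\newcommand{\CC}{\mathscr C}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\EE}{\mathcal E}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ee}{\mathsf e}
\newcommand{\Rae}{\R_{\mathrm{an},\exp}}
\newcommand{\ats}[1]{\CC^{#1}\text{-}\mathtt{ats}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\cl}{\operatorname{Cl}}
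\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[2]{\par\smallskip\noindent{\sc Step #1.} \emph{#2.}}

\begin{document}

\title[Smooth approximations in subanalytic and exponential geometry]
{Smooth approximations in subanalytic and exponential geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A triangulable set $Y\subset\R^n$ is a $\CC^\infty$-approximation target space if continuous maps into $Y$, defined on locally compact subsets of Euclidean spaces, are strong limits of $\CC^\infty$ maps into $Y$. We prove that \emph{every locally compact set that is locally definable in $\Rae$ has this property}. This covers locally compact semialgebraic and subanalytic sets and all real analytic sets, in every dimension and with no properness assumption. The main step is that \emph{every compact set definable in $\Rae$ has a definable triangulation of class $\CC^\infty$}, which also smooths a given continuous definable map. Such triangulations were known for finite orders of differentiability and, in class $\CC^\infty$, for subanalytic sets in low dimensions. Both results fail in some o-minimal structures. As a by-product we obtain mild parametrizations, uniform in families, of bounded sets definable in $\Rae$.
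\end{abstract}

\maketitle

\section{Introduction, main theorems and corollaries}

Continuous maps are easy to construct, but calculus applies only to smooth ones, so it is useful to know when the latter are dense among the former. For a smooth target manifold, Whitney's approximation theorem and a tubular retraction settle the question. A singular target has no smooth retraction, and the answer depends on its singularities.

Let $r$ be a positive integer or $\infty$. A map on a subset of $\R^m$ is \emph{of class $\CC^r$} if it extends to a $\CC^r$ map on an open neighborhood. Following Fernando and Ghiloni \cite{FG}, a triangulable set $Y\subset\R^n$ is a \emph{$\CC^r$-approximation target space}, or a $\ats r$, if the following holds. For every locally compact set $X\subset\R^m$ and all continuous maps $f:X\to Y$ and $\varepsilon:X\to(0,+\infty)$, there is a $\CC^r$ map $g:X\to Y$ with $\|g-f\|<\varepsilon$ on $X$. The set $Y$ is \emph{weakly $\CC^r$ triangulable} if there are a locally finite simplicial complex $L$ of some $\R^q$ and a homeomorphism $|L|\to Y$ that is $\CC^r$ on each closed simplex.

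\begin{thm}[{\cite[Thm.1.6]{FG}}]\label{thm:FG}
If $Y\subset\R^n$ is weakly $\CC^r$ triangulable, then $Y$ is a $\ats r$.
\end{thm}

With the $\CC^1$ triangulations of Ohmoto and Shiota \cite{OS}, this gave $\CC^1$ approximation for subanalytic and o-minimal targets. For singular analytic targets, $\CC^\infty$ approximation was proved in \cite[Thm.1.15]{FG} when the set is global analytic and the map is proper. Paw\l ucki later reached every finite order.

\begin{thm}[\cite{P1,P2}]\label{thm:P}
Let $p$ be a positive integer. A locally compact set that is locally definable in an o-minimal structure on $\R$ has a triangulation of class $\CC^p$, and hence is a $\ats p$.
\end{thm}

Carbone \cite{Ca} refined this to $\CC^p$ approximations that preserve the image. Very recently, Fernando, Ghiloni and Paw\l ucki \cite{FGP} obtained strict $\CC^\infty$ triangulations of subanalytic sets in low dimensions, with applications to approximation. Here we prove the case $r=\infty$ in all dimensions and for a larger class of sets.

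\subsection{Locally definable sets}
The structure $\Rae$ is generated by the globally subanalytic sets and the graph of $\exp:\R\to\R$. It is o-minimal \cite{DM,DMM}. Unless otherwise stated, \emph{definable} means definable in $\Rae$. A set $Y\subset\R^n$ is \emph{locally definable} if each point of $Y$ is the center of a ball whose intersection with $Y$ is definable.

\begin{thm}\label{thm:main1}
Every locally compact locally definable set is weakly $\CC^\infty$ triangulable. Consequently, it is a $\ats\infty$.
\end{thm}

Subanalytic subsets of open subsets of $\R^n$ are locally definable, so we obtain:

\begin{cor}
Every locally compact subanalytic set, and in particular every locally compact semialgebraic set, is a $\ats\infty$.
\end{cor}

\begin{cor}
Every real analytic subset of an open subset of $\R^n$ is a $\ats\infty$.
\end{cor}

The last corollary removes both the global equations and the properness from \cite[Thm.1.15]{FG}. By Theorem \ref{thm:main1}, the relative approximation theorems of \cite{FG} also apply to all these targets with $r=\infty$.

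\subsection{Strict $\CC^\infty$ triangulations}
Theorem \ref{thm:main1} rests on the following result, which extends the main theorem of \cite{P1} to class $\CC^\infty$ for $\Rae$. For subanalytic data this is the problem studied in \cite{FGP} (see Statement 1.5 there). We write $\sigma^0$ for the relative interior of a simplex $\sigma$.

\begin{thm}\label{thm:main2}
Let $A\subset\R^n$ be a compact definable set, $f:A\to\R^s$ a continuous definable map and $\EE$ a finite family of definable subsets of $A$. There exist a finite simplicial complex $K$ of $\R^n$ and a definable homeomorphism $h:|K|\to A$ such that:
\begin{itemize}
\item[(i)] $h$ and $f\circ h$ are of class $\CC^\infty$ on $|K|$;
\item[(ii)] $h|_{\sigma^0}$ is an analytic embedding for each $\sigma\in K$;
\item[(iii)] $h^{-1}(E)$ is a union of open simplices of $K$ for each $E\in\EE$.
\end{itemize}
If $A=|K_0|$ for a finite simplicial complex $K_0$, we can require in addition:
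\begin{itemize}
\item[(iv)] $K$ is a subdivision of $K_0$ and $h(\Delta)=\Delta$ for each $\Delta\in K_0$.
\end{itemize}
\end{thm}

The $\CC^\infty$ extensions in (i) are not claimed to be definable.

\subsection{Sharpness}
Class $\CC^\infty$ cannot be improved to class $\CC^\omega$ in Theorem \ref{thm:main1}, even for $Y=\{xy=0\}$ \cite[Ex.1.17]{FG}. In view of Theorem \ref{thm:P}, one might hope to replace $\Rae$ by an arbitrary o-minimal structure. This is impossible.

\begin{example}
Gu\'enet \cite{Gu} constructed an o-minimal structure that defines a nowhere smooth function $f$, that is, one that is $\CC^\infty$ on no non-empty open set. Choose a closed ball $D$ on which $f$ is continuous, and let $Y$ be the graph of $f|_D$. By Theorem \ref{thm:P}, $Y$ is a $\ats p$ for every finite $p$. However, \emph{$Y$ is not a $\ats\infty$}.

Suppose that a $\CC^\infty$ map $(g_1,g_2):D\to Y$ is close to $x\mapsto(x,f(x))$. By Brouwer's theorem $g_1(D)$ contains a ball. By Sard's theorem $g_1$ is a local diffeomorphism at some interior point of $D$. Then $f=g_2\circ g_1^{-1}$ is $\CC^\infty$ on a non-empty open set, which is a contradiction.
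\end{example}

We do not characterize the o-minimal structures for which Theorem \ref{thm:main1} holds. The next example shows that Theorem \ref{thm:main2} needs the exponential even for semialgebraic data.

\begin{example}
Let $A:=[-1,1]$ and $f(x):=|x|$. If $h$ is a homeomorphism from an interval onto $A$ and both $h$ and $|h|$ are $\CC^\infty$, then all derivatives of $h$ vanish at $h^{-1}(0)$. Hence $h$ is not definable in any polynomially bounded o-minimal structure.
\end{example}

\subsection{A by-product: mild parametrizations}
A proof in class $\CC^\infty$ needs one finite decomposition that controls the derivatives of all orders. The one we construct satisfies Gevrey estimates.

\begin{thm}\label{thm:mild}
Let $\gamma>1$, let $X\subset\R^p\times[-R,R]^n$ be definable and let $f:X\to\R^s$ be a bounded definable map. There are constants $J$ and $C$ with the following property. Each fiber $X_a$, $a\in\R^p$, is the disjoint union of the images of at most $J$ definable injective analytic immersions $\phi:(0,1)^d\to\R^n$, where $d\le n$ depends on $\phi$. For each of them $f(a,\phi(\cdot))$ is analytic and
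\[
\|D^\alpha\phi\|+\|D^\alpha(f(a,\phi(\cdot)))\|\le C^{|\alpha|+1}(\alpha!)^\gamma\quad\text{for all }\alpha\in\N^d.
\]
\end{thm}

These are \emph{mild parametrizations} in the sense of Pila, who conjectured their existence for sets definable in $\R_{\exp}$ \cite{Pi}. Our charts are definable in $\Rae$. Mild parametrizations were known for subanalytic families \cite{BN} and power-subanalytic sets \cite{VH}, and do not exist in every o-minimal structure \cite{Th}. For related recent work on preparation and point counting in $\Rae$, see \cite{BCN}.

\subsection{Structure of the article}
Section \ref{s2} fixes terminology and proves a smoothness criterion. In Section \ref{s3} we write a bounded definable map as a Gevrey function of one well-chosen variable and of functions of the parameters, and we deduce Theorem \ref{thm:mild}. The scale of iterated logarithms used there comes from \cite{LR,DS}, the tower of field extensions comes from \cite{DMM}, and the substitution $e^{-1/t^\kappa}$ is familiar from \cite{Pi,VH}. Section \ref{s4} proves Theorems \ref{thm:main2} and \ref{thm:main1}. Its general plan, which is to reparametrize the fibers of a projection and then apply induction to the base, is that of \cite{P1}. The new ingredients there are Lemma \ref{lem:control} and Proposition \ref{prop:chain}.

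\section{Preliminaries on definable sets and flat functions}\label{s2}

We use freely the basic theory in \cite{vD}, including the definable Tietze theorem, and analytic cell decomposition for $\Rae$ \cite{DM}. We single out two facts from \cite[Ch.7, \S4 and Ch.8, \S3]{vD}.
\begin{itemize}
\item[(D1)] If $Z\subset\R^n$ is definable and $\dim Z<n$, then after a rotation every line parallel to the last axis meets $Z$ in a finite set.
\item[(D2)] Let $\varnothing\neq B_0\subset B$ be compact definable sets. There are a compact definable neighborhood $U$ of $B_0$ in $B$, a continuous definable retraction $\pi:U\to B_0$ and a continuous definable function $\chi:B\to[0,1]$ with support in $\Int_B(U)$ and $\chi|_{B_0}=1$. We may take $\|x-\pi(x)\|$ uniformly as small as we wish.
\end{itemize}

\begin{define}
Let $\Omega\subset\R^k$ be a bounded open definable set and let $\Phi:\Omega\to\R^s$ be definable and analytic. We call $\Phi$ \emph{tame} if $D^\alpha\Phi$ is bounded for each $\alpha\in\N^k$. We call it \emph{$\gamma$-Gevrey} if $\|D^\alpha\Phi\|\le C^{|\alpha|+1}(\alpha!)^\gamma$ for some $C$ and all $\alpha$.
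\end{define}

Both classes are stable under composition, $\Phi\circ\Phi'$ being defined on $\Phi'^{-1}(\Omega)$. For $\gamma$-Gevrey maps this is classical \cite{Ge}, and the constant of the composition is bounded in terms of the constants of the factors and the dimensions.

A \emph{polytope} is a compact convex polyhedron with non-empty interior. By Whitney's extension theorem \cite{W}, a continuous map on a polytope $P$ is $\CC^\infty$ if and only if it is $\CC^\infty$ on $\Int(P)$ and each of its derivatives is bounded there. The next lemma is a standard interpolation argument.

\begin{lem}\label{lem:flat}
Let $P$ be a polytope, $\beta:P\to[0,+\infty)$ a Lipschitz function and $f:P\to\R^s$ a continuous map that is $\CC^\infty$ on $V:=\Int(P)\cap\{\beta>0\}$. Suppose that:
\begin{itemize}
\item[(a)] for each $N$ we have $\|f\|\le C_N\beta^N$ on $P$;
\item[(b)] for each $k$ there is $N_k\ge0$ with $\|D^kf\|\le C_k\beta^{-N_k}$ on $V$.
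\end{itemize}
Then $f$ is $\CC^\infty$ on $P$.
\end{lem}
\begin{proof}
We may assume $\beta\le1$. For $p\in V$ and $0<t\le1$ put $P_t:=p+t(\Int(P)-p)$. There is $c\in(0,1)$ such that $\beta(p)/2\le\beta\le2\beta(p)$ on $P_t$ whenever $t\le c\beta(p)$. For such $t$, Taylor's formula and the equivalence of norms on polynomials of degree $\le k$ give
\[
\|D^kf(p)\|\le C\Big(t^{-k}\sup_{P_t}\|f\|+t\sup_{P_t}\|D^{k+1}f\|\Big),
\]
with $C$ independent of $p$ and $t$. Take $t:=c\beta(p)^M$ with $M:=N_{k+1}+2$, and use (a) with $N\geq kM+2$. We get $\|D^kf\|\le C'\beta^2$ on $V$. As $\beta$ is Lipschitz, each $D^kf$, extended by zero, is differentiable with zero differential at the points of $\Int(P)\setminus V$. So $f$ is $\CC^\infty$ on $\Int(P)$ with bounded derivatives.
\end{proof}

\section{Proof of Theorem \ref{thm:mild}}\label{s3}

We need two tools:
\begin{itemize}
\item a description of the bounded elements of certain field extensions (\S\ref{ss:fields});
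\item a uniformization in one variable with parameters (\S\ref{ss:unif}).
\end{itemize}
The theorem is proved in \S\ref{ss:mild}. Fix $\gamma>1$ and an integer $\kappa\ge1/(\gamma-1)$.

\subsection{Bounded elements of field extensions}\label{ss:fields}
Let $\RR$ be a $|\R|^+$-saturated elementary extension of $\Rae$. Every definable set or map extends to $\RR$. For $a,b\in\RR$ write $a\preceq b$ if $|a|\le n|b|$ for some $n\in\N$. Write $a\asymp b$ if $a\preceq b\preceq a$, and $a\prec b$ if $b\not\preceq a$. An element $a$ is \emph{bounded} if $a\preceq1$, and \emph{infinite} otherwise. The bounded elements of a subfield $\KK$ form a ring $\OO_\KK$.

For a set $S$ of bounded elements, let $[S]$ be the set of all values $\Phi(a_1,\dots,a_k)$, where $\Phi$ is a $\gamma$-Gevrey function, $a_i\in S$, and $(a_1,\dots,a_k)$ lies in the extension of the domain of $\Phi$. Then $S\subset[S]=[[S]]$. If $b$ is a tuple in $[S]$ and $U$ is real analytic near the standard part of $b$, then $U(b)\in[S]$. In particular, $[S]$ is a ring.

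A subfield $\KK\supset\R$ of $\RR$ is \emph{closed} if it is stable under all globally subanalytic functions. We write $\KK\langle t\rangle$ for the closed field generated by $\KK$ and $t$. We rely on two known theorems.
\begin{itemize}
\item[(E)] Every definable function is given piecewise by terms built from ring operations, restricted analytic functions, $\exp$ and $\log$ \cite[Cor.4.7]{DMM}. Hence a closed field stable under $\exp$ and $\log$ is stable under all definable functions.
\item[(P)] Let $f:\R^m\times\R\to\R$ be globally subanalytic. There is a finite globally subanalytic partition of $\R^{m+1}$ each of whose pieces either is a graph over a subset of $\R^m$, or satisfies $t\ne\theta$ and
\begin{equation}\label{eq:prep}
f(x,t)=a\,|t-\theta|^q\,U\big(c_1|t-\theta|^{q_1},\dots,c_k|t-\theta|^{q_k}\big).
\end{equation}
Here $q,q_i\in\Q$ and $a,\theta,c_i$ are globally subanalytic functions of $x$. The arguments of $U$ are bounded, and $U$ is analytic and has no zeros near the closure of their range \cite{LR,Pa}.
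\end{itemize}
By (P), if $\KK$ is closed and $t\notin\KK$, each element of $\KK\langle t\rangle$ has the form \eqref{eq:prep} with $a,\theta,c_i\in\KK$. The arguments of $U$ are bounded, and $U$ is analytic and non-zero at their standard part.

\begin{lem}\label{lem:ext}
Let $\KK$ be a closed field and $t\in\RR\setminus\KK$.
\begin{itemize}
\item[(i)] Suppose $t>0$ and $t\not\asymp c$ for all $c\in\KK$. Then each element of $\KK\langle t\rangle$ is $\asymp ct^q$ for some $c\in\KK$ and $q\in\Q$. Moreover $\OO_{\KK\langle t\rangle}\subset[S]$, where $S$ is the set of bounded elements of the form $ct^q$.
\item[(ii)] Suppose that for each $\theta\in\KK$ there is $\nu\in\KK$ with $u:=(t-\theta)/\nu\asymp1$. Then each element of $\KK\langle t\rangle$ is $\asymp$ to an element of $\KK$. The rings $[\OO_\KK,u]$, for all such $u$, are totally ordered by inclusion, and their union contains $\OO_{\KK\langle t\rangle}$.
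\end{itemize}
\end{lem}
\begin{proof}
(i) Either $\theta\prec t$ and $|t-\theta|=t(1-\theta/t)$, or $t\prec\theta$ and $|t-\theta|=|\theta|(1-t/\theta)$. So each $c|t-\theta|^q$ equals $c't^{q'}(1+\epsilon)^q$ with $c'\in\KK$, $q'\in\Q$ and an infinitesimal $\epsilon\in S$. Substitute this in \eqref{eq:prep}.

(ii) Substitute $c|t-\theta|^q=(c|\nu|^q)|u|^q$ in \eqref{eq:prep}, and note that $|u|^q$ is analytic near the standard part of $u$. If $u'=(t-\theta')/\nu'\asymp1$ and $|\nu'|\le|\nu|$, then $u=(\theta'-\theta)/\nu+(\nu'/\nu)u'$. Both coefficients lie in $\OO_\KK$, so $u\in[\OO_\KK,u']$.
\end{proof}

\begin{lem}\label{lem:exp}
Let $w_1,\dots,w_k$ be positive infinite elements with $w_i\prec w_1$ for $i\ge2$. Let $\lambda_1,\dots,\lambda_k\in\R$ with $\lambda_1>0$. Then
$\exp(-\sum_i\lambda_iw_i)\in[w_1^{-1/\kappa},\dots,w_k^{-1/\kappa}]$.
\end{lem}
\begin{proof}
Consider $\Phi(\omega):=\exp(-\sum_i\lambda_i\omega_i^{-\kappa})$ on
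$\Omega:=\{\omega\in(0,1)^k:\ \omega_1<c\,\omega_i\text{ for }i\ge2\}$.
For small $c>0$, $\Phi$ is holomorphic on the polydisc of center $\omega\in\Omega$ and radius $c\omega_1$, and is bounded there by $\exp(-\lambda_1\omega_1^{-\kappa}/2)$. Cauchy's inequalities give
\[
|D^\alpha\Phi(\omega)|\le\alpha!\,(c\omega_1)^{-|\alpha|}\exp(-\lambda_1\omega_1^{-\kappa}/2)\le C^{|\alpha|}\,\alpha!\,|\alpha|^{|\alpha|/\kappa}.
\]
Thus $\Phi$ is $\gamma$-Gevrey. The point $(w_i^{-1/\kappa})_i$ lies in the extension of $\Omega$.
\end{proof}

\subsection{Uniformization in one variable}\label{ss:unif}

\begin{prop}\label{prop:local}
Let $a\in\RR^m$ and $b\in\RR$. Let $\MM$ and $\LL$ be the fields of values of all definable functions at $a$ and at $(a,b)$, respectively. Then each finite subset of $\OO_\LL$ is contained in $[\OO_\MM,u]$ for some $u\in\OO_\LL$.
\end{prop}
\begin{proof}
We may assume $b\notin\MM$.

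\step{I}{Iterated logarithms} Put $t_0:=b$. Given $t_i\notin\MM$, choose if possible $\theta_i\in\MM$ such that $y_i:=t_i-\theta_i$ is not $\asymp$ to any element of $\MM$. Then put $z_i:=|y_i|$ and $t_{i+1}:=\log z_i\notin\MM$. If no such $\theta_i$ exists, the process stops at $t_i$. Note that $b$ is recovered from any $t_i$ by using $\exp$ and elements of $\MM$.

We claim: \emph{there are a closed field $\KK_0$ with $\MM\subset\KK_0\subset\LL$, stable under $\log$ and containing some $t_i$, and a totally ordered family of rings $[\OO_\MM,u]$, with $u\in\OO_\LL$, whose union $\mathcal A$ contains $\OO_{\KK_0}$.} Observe that $[\mathcal A]=\mathcal A$ for any such union.

To check that a closed field is stable under $\log$, it suffices to show that each positive element is $\asymp$ to a positive element of the field whose logarithm is in the field. Indeed, $\log$ is globally subanalytic on each interval $[1/n,n]$. So if the process stops at $t_i$, the claim follows from Lemma \ref{lem:ext}(ii) with $\KK_0:=\MM\langle t_i\rangle$.

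\step{II}{Proof of the claim when the process does not stop} Each $z_{i+1}$ is infinite, since otherwise $z_i\asymp e^{\theta_{i+1}}\in\MM$. We have $\log z_i=\theta_{i+1}+y_{i+1}$ and $y_{i+1}\not\asymp\theta_{i+1}$, so $z_{i+1}\preceq\log z_i$. Hence $z_1\succ z_2\succ\cdots\succ1$. Put $\omega_i:=z_i^{-1/\kappa}$ for $i\ge1$.

Call $\mm=cz_0^{q_0}\cdots z_k^{q_k}$ a \emph{monomial} if $c\in\MM\setminus\{0\}$ and $q_i\in\Q$. Then
\begin{equation}\label{eq:log}
\log|\mm|=\theta+q_0y_1+\dots+q_ky_{k+1}\quad\text{for some }\theta\in\MM.
\end{equation}
No two non-zero summands are $\asymp$. So if some $q_i\ne0$, one summand dominates all the others and is infinite. In particular $\mm\not\asymp1$.

If moreover $\mm$ is bounded, the dominant summand is negative and Lemma \ref{lem:exp} applies. When $\theta$ is infinite we take $|\theta|$ as one of the $w_i$. When $\theta$ is bounded we split off the factor $e^\theta\in\OO_\MM$. Thus each bounded monomial satisfies
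\[
\mm\in\big[\OO_\MM\cup\{\omega_{i+1}:\ q_i\ne0\}\big].
\]
Taking $\mm=\omega_i$ gives $\omega_i\in[\OO_\MM,\omega_{i+1}]$. So the rings $[\OO_\MM,\omega_i]$ increase with $i$, and their union $\mathcal A$ contains all bounded monomials.

Put $\MM_0:=\MM$ and $\MM_{k+1}:=\MM_k\langle z_k\rangle$. We show by induction that \emph{each non-zero element of $\MM_k$ is $\asymp$ to a monomial in $z_0,\dots,z_{k-1}$, and $\OO_{\MM_k}\subset\mathcal A$}. If this holds for $k$, then by \eqref{eq:log} $z_k$ is not $\asymp$ to any element of $\MM_k$, so Lemma \ref{lem:ext}(i) applies. Each non-zero $cz_k^q$ with $c\in\MM_k$ is a monomial times a unit of $\OO_{\MM_k}$. This gives the assertion for $k+1$.

The field $\KK_0:=\bigcup_k\MM_k$ is stable under $\log$ by \eqref{eq:log}, and the claim is proved.

\step{III}{Adjoining exponentials} By Zorn's lemma, choose a maximal closed field $\KK$ such that $\KK_0\subset\KK\subset\LL$, $\KK$ is stable under $\log$, and $\OO_\KK\subset\mathcal A$. Suppose that $v\in\KK$ and $t:=e^v\notin\KK$. If $t\asymp c$ for a positive $c\in\KK$, then $v-\log c\in\OO_\KK$, so $t=ce^{v-\log c}\in\KK$. Hence there is no such $c$, and Lemma \ref{lem:ext}(i) applies.

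As $\log|ct^q|=\log|c|+qv\in\KK$ for non-zero $c\in\KK$, the field $\KK\langle t\rangle$ is stable under $\log$. A bounded element $ct^q$ with $c,q\ne0$ is infinitesimal, so it equals $\pm e^{-w}$ for a positive infinite $w\in\KK$. By Lemma \ref{lem:exp} it lies in $[\OO_\KK]\subset\mathcal A$. Thus $\OO_{\KK\langle t\rangle}\subset\mathcal A$, which contradicts maximality.

Therefore $\KK$ is stable under $\exp$. It contains $b$, so $\KK=\LL$ by (E). Hence $\OO_\LL\subset\mathcal A$, as required.
\end{proof}

\begin{prop}\label{prop:bands}
Let $D\subset\R^m\times\R$ be definable, and let $F(x,y)$ be a bounded definable map on $D$ that has $y$ as one of its components. There is a cell decomposition, compatible with $D$ and with any finitely many given definable sets, with the following property. For each band $\{x\in C,\ \xi(x)<y<\xi'(x)\}\subset D$ there is a definable function $\psi$ on $C\times(0,1)$ such that each $\psi(x,\cdot)$ is an increasing diffeomorphism onto $(\xi(x),\xi'(x))$ and
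\[
F(x,\psi(x,u))=\Phi(g(x),u),
\]
where $\Phi$ is $\gamma$-Gevrey and $g$ is bounded and definable.
\end{prop}
\begin{proof}
Let $(a,b)$ be a point of the extension of $D$. By Proposition \ref{prop:local}, it lies in the extension of a definable set on which
\[
F(x,y)=\Phi_0(g_0(x),t(x,y)),
\]
with $\Phi_0$ a $\gamma$-Gevrey map and $g_0,t$ bounded and definable. By saturation, finitely many such sets cover $D$. Take a cell decomposition compatible with them and with the given sets, such that on each band in $D$ the corresponding function $t$ is $\CC^1$.

Differentiating the component $y$ of the identity gives $\partial_yt\ne0$. Let $t_0(x)$ and $t_1(x)$ be the limits of $t(x,\cdot)$ at $\xi(x)$ and $\xi'(x)$. Define $\psi$ by $t(x,\psi(x,u))=(1-u)t_0(x)+ut_1(x)$, and put $g:=(g_0,t_0,t_1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:mild}}\label{ss:mild}
We use induction on $n$, the case $n=0$ being trivial. Write the points of $X$ as $(a,z,y)$ with $z\in\R^{n-1}$, and put $x:=(a,z)$. Apply Proposition \ref{prop:bands} to $F:=(z,y,f)$ on $X$. It suffices to treat each cell separately.

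For the graph of a function $\xi$ over a cell $C$, apply the induction hypothesis to $C$ and $F(x,\xi(x))$. Each resulting chart $\phi'$ of $C_a$ gives the chart $w\mapsto(\phi'(w),\xi(a,\phi'(w)))$.

For a band over $C$, apply the induction hypothesis to $C$ and $g$, and put $\phi(w,u):=(\phi'(w),\psi(a,\phi'(w),u))$. This is an injective immersion. The map $F(a,\phi(w,u))=\Phi(g(a,\phi'(w)),u)$ is $\gamma$-Gevrey with a constant independent of $a$. \qed

\begin{cor}\label{cor:growth}
Let $F:\R^n\to\R^s$ be continuous and definable, let $W$ be an open ball, and let $Z_0$ be a closed definable set of dimension $<n$. There is a definable $1$-Lipschitz function $\varrho:\R^n\to[0,1]$ whose zero set $Z$ contains $Z_0$ and has dimension $<n$, such that $F$ is analytic on $W\setminus Z$ and
\[
\|D^\alpha F\|\le C_\alpha\,\varrho^{-2|\alpha|}\quad\text{on }W\setminus Z,\text{ for all }\alpha.
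\]
\end{cor}
\begin{proof}
Apply Theorem \ref{thm:mild} to $W$ and $F$. Let $\phi_j$ be the $n$-dimensional charts and $W_j$ their open images. Put $Z:=Z_0\cup(\cl(W)\setminus\bigcup_jW_j)$. Define $\lambda$ to be $0$ on $Z$, $\min\{1,|\det D\phi_j|\circ\phi_j^{-1}\}$ on $W_j\setminus Z$, and $1$ elsewhere.

Differentiating $F=(F\circ\phi_j)\circ\phi_j^{-1}$ and using Cramer's rule gives $\|D^\alpha F\|\le C_\alpha\lambda^{-2|\alpha|}$ on $W\setminus Z$. As $\lambda$ is continuous and positive off the closed set $Z$, we can take $\varrho(p):=\inf_q(\lambda(q)+\|p-q\|)$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main2} and \ref{thm:main1}}\label{s4}

Two further tools are needed:
\begin{itemize}
\item a lemma that reduces the smoothness of a family to that of finitely many continuous functions of the parameters (\S\ref{ss:reg});
\item a parametrization of the fibers of a projection that varies continuously with the base point (\S\ref{ss:chain}).
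\end{itemize}
The theorems are proved in \S\ref{ss:tri} and \S\ref{ss:loc}. Put $I:=[0,1]$. Let $\ee(t):=e^{-1/t}$ for $t>0$ and $\ee(t):=0$ for $t\le0$.

\subsection{Regular families}\label{ss:reg}
Let $B$ be a definable set. A definable map $G:B\times I\to\R^s$ is \emph{regular} if each $G(x,\cdot)$ is continuous and
\begin{equation}\label{eq:reg}
G(x,u)=\Phi(g(x),u)\quad\text{for }x\in B,\ 0<u<1,
\end{equation}
where $\Phi$ is tame and $g$ is bounded and definable. The map $g$ need not be continuous.

Bounded definable maps that do not depend on $u$ are regular. Regularity is preserved by sums, tuples, definable changes of base, and composition with a tame map whose domain contains the image. It is also preserved by substitutions $u\mapsto(1-u)p(x)+up'(x)$ with definable $0\le p<p'\le1$. A map that is regular over each piece of a finite definable partition of $B$ is regular: add to $g$ a component that records the piece.

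The maps $G(x,\cdot)$ are uniformly Lipschitz. So $G$ is continuous at all points of $\{x\}\times I$ whenever $g$ is continuous at $x$. In particular, if $B$ is compact and non-empty, there is a compact definable $B_0\subset B$ with $\dim B_0<\dim B$ such that $g$ and $G$ are continuous over $B\setminus B_0$.

\begin{lem}\label{lem:control}
Let $B$ be compact and let $G$ be regular and continuous. There is a continuous definable map $g^*:B\to\R^k$ with the following property. If $P$ is a polytope, $\varphi:P\to B$ is continuous and $g^*\circ\varphi$ is $\CC^\infty$, then $G(\varphi(w),u)$ is $\CC^\infty$ on $P\times I$.
\end{lem}
\begin{proof}
We use induction on $\dim B$, with $g$ and $B_0$ as above. If $B_0=\varnothing$, take $g^*:=g$. Otherwise let $g_0^*$ be given by the induction hypothesis for $G|_{B_0\times I}$, and take $U,\pi,\chi$ as in (D2). Put $G_0(x,u):=\chi(x)G(\pi(x),u)$, extended by zero. The function
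\[
o(x):=\dist(x,B_0)+\max_{u\in I}\|G(x,u)-G_0(x,u)\|
\]
is continuous and definable, and its zero set is $B_0$. For a large constant $C$, the equation $o=C\ee(\beta)$ defines a continuous definable function $\beta\ge0$ with the same zero set. Let $g_1$ be a continuous definable extension of $g_0^*\circ\pi$ to $B$, and put
\[
g^*:=(\chi,\ g_1,\ \beta,\ \beta g).
\]
This map is continuous, because $g$ is bounded and is continuous off $B_0$.

Suppose that $g^*\circ\varphi$ is $\CC^\infty$. Then $G_0(\varphi(w),u)$ is $\CC^\infty$. Indeed, near a point with $\varphi(w)\in\Int_B(U)$ we apply the induction hypothesis to $\pi\circ\varphi$ on a small polytope, and near any other point the map vanishes.

Where $\beta\circ\varphi>0$, the map $g\circ\varphi=((\beta g)\circ\varphi)/(\beta\circ\varphi)$ is $\CC^\infty$, and each of its derivatives is bounded by a constant times a power of $1/(\beta\circ\varphi)$. By \eqref{eq:reg}, $(G-G_0)(\varphi(w),u)$ satisfies condition (b) of Lemma \ref{lem:flat} for $\beta\circ\varphi$. It satisfies (a) because it is bounded by $C\ee(\beta\circ\varphi)$. So it is $\CC^\infty$, as required.
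\end{proof}

\subsection{Continuous chains of charts}\label{ss:chain}
Write the points of $\R^n$ as $(x,y)\in\R^{n-1}\times\R$. In this subsection we fix $R>0$ and a continuous definable map $F$ on $\R^n$ that has $x$ and $y$ among its components. We take $\varrho$ and $Z$ as in Corollary \ref{cor:growth} for the ball $W$ of center $0$ and radius $2R+1$. We assume that \emph{every vertical line meets $Z$ in a finite set}. Let $B$ be a compact definable subset of $\{\|x\|\le R\}$.

\begin{define}
A \emph{chart over $B$} is a definable function $\psi:B\times I\to[-R,R]$ such that $F(x,\psi(x,u))$ is regular and, for each $x\in B$, one of the following holds:
\begin{itemize}
\item $\psi(x,\cdot)$ is constant;
\item $\partial_u\psi(x,u)>0$ and $(x,\psi(x,u))\notin Z$ for all $u\in(0,1)$.
\end{itemize}
Let $a\le b$ be definable functions on $B$. A \emph{chain from $a$ to $b$} is a sequence of charts $\psi_1,\dots,\psi_J$ with $\psi_1(\cdot,0)=a$, $\psi_j(\cdot,1)=\psi_{j+1}(\cdot,0)$ and $\psi_J(\cdot,1)=b$.
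\end{define}

A chart $\psi$ can be \emph{truncated} to $[a,b]$, for definable functions $-R\le a\le b\le R$, as follows. Let $c(x)$ and $c'(x)$ be the points of $[a(x),b(x)]$ nearest to $\psi(x,0)$ and $\psi(x,1)$. If $c(x)=c'(x)$, the new chart has this constant value. Otherwise it is $\psi(x,(1-u)p+up')$, where $\psi(x,p)=c(x)$ and $\psi(x,p')=c'(x)$.

The result is a chart, and it is continuous over any open subset of $B$ over which $\psi,a,b$ are continuous. Indeed, $p$ and $p'$ are continuous where $c<c'$, and elsewhere the chart is squeezed between $c$ and $c'$. Truncating all charts of a chain from $-R$ to $R$ gives a chain from $a$ to $b$.

\begin{prop}\label{prop:chain}
There is a chain of continuous charts over $B$ from $-R$ to $R$.
\end{prop}
\begin{proof}
We use induction on $\dim B$.

\step{I}{A discontinuous chain} Apply Proposition \ref{prop:bands} to $F$ on $B\times[-R,R]$, compatibly with $Z$. As $Z$ has finite fibers, no band meets $Z$. Over each cell of $B$, list the functions given by the proposition from bottom to top and extend them by continuity to $u=0,1$. Add constant charts so that all lists have the same length. This yields a chain $(\phi_k)_k$ over $B$ from $-R$ to $R$.

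This chain is continuous over $B\setminus B_0$, for some compact definable $B_0$ with $\dim B_0<\dim B$. We may assume $B_0\ne\varnothing$. By induction there is a continuous chain $\psi_1,\dots,\psi_J$ over $B_0$ from $-R$ to $R$. Take $U,\pi,\chi$ as in (D2), with $\|x-\pi(x)\|<\ee(1/4)$. Define a continuous function $\beta:U\to[0,1/4)$ by $\|x-\pi(x)\|=\ee(\beta(x))$.

\step{II}{A tame correction term} We claim: \emph{the map
\[
\Theta(p,v,\beta):=F\big(p+\ee(\beta)(v,0)\big)-F(p)
\]
is tame on the set $\{\|p\|<2R,\ \|v\|<2,\ 0<\beta<\min\{1/4,\varrho(p)\}\}\subset\R^n\times\R^{n-1}\times\R$.}

For $0<\beta<1/4$ we have $2\ee(\beta)<\beta/2$. So the segment from $p$ to $p+\ee(\beta)(v,0)$ lies in $W\cap\{\varrho>\beta/2\}$, and
\[
\Theta=\ee(\beta)\int_0^1DF\big(p+t\ee(\beta)(v,0)\big)(v,0)\,dt.
\]
By Corollary \ref{cor:growth}, each derivative of $\Theta$ is bounded by $C\ee(\beta)\beta^{-N}$ for suitable $C$ and $N$. This proves the claim.

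\step{III}{Extension of the charts $\psi_j$ to $U$} Fix $j$. For $x\in U$ and $0\le t\le1/2$ put
\[
m(x,t):=t\cdot\min\big\{\varrho\big(\pi(x),\psi_j(\pi(x),u)\big):\ t\le u\le1-t\big\}.
\]
This function is continuous. Let $U'$ be the open subset of $U$ where $\psi_j(\pi(x),\cdot)$ is not constant. For $x\in U'$ the minimum above is non-decreasing in $t$ and positive for $t>0$, so $m(x,\cdot)$ increases strictly from $0$. Hence the equation
\[
m(x,t_j(x))=\min\{\beta(x),m(x,1/2)\}
\]
defines a continuous function $t_j$ on $U'$, which vanishes on $U'\cap B_0$. Put $t_j:=1/2$ on $U\setminus U'$, and define
\[
\psi_j^*(x,u):=\psi_j\big(\pi(x),\,t_j(x)+u(1-2t_j(x))\big).
\]
This function equals $\psi_j$ over $B_0$. It is continuous over $U'$. It is also continuous at the points over $U\setminus U'$, since it lies between $\psi_j(\pi(x),0)$ and $\psi_j(\pi(x),1)$.

We claim: \emph{$\psi_j^*$ is a chart over $U$.} This is clear over $B_0$ and over $\{t_j=1/2\}$. For any other $x$, the point $p:=(\pi(x),\psi_j^*(x,u))$ satisfies $\varrho(p)\ge\beta(x)/t_j(x)>2\beta(x)$. As $\varrho$ is $1$-Lipschitz, $(x,\psi_j^*(x,u))\notin Z$. With the unit vector $v(x):=(x-\pi(x))/\|x-\pi(x)\|$, we have
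\[
F(x,\psi_j^*(x,u))=F(p)+\Theta(p,v(x),\beta(x)).
\]
Both $p$ and $F(p)$ are regular in $(x,u)$, because $\psi_j$ is a chart. By Step II so is the sum, and the claim follows.

\step{IV}{Filling the gaps} Truncate each $\psi_j^*$ to $[-R,-R+2R\chi]$, extend it by $-R$ outside $U$, and keep its name. We obtain continuous charts over $B$ that equal $\psi_j$ over $B_0$. Put
\[
a_0:=-R,\qquad a_j:=\psi_j^*(\cdot,1),\qquad b_{j-1}:=\psi_j^*(\cdot,0),\qquad b_J:=R
\]
for $1\le j\le J$. These functions are continuous, and $a_j\le b_j$ with equality on $B_0$.

Fill each gap $[a_j,b_j]$, $0\le j\le J$, with the truncation of the chain $(\phi_k)_k$. The inserted charts are continuous over $B\setminus B_0$. They are continuous at the points over $B_0$ too, because they lie between $a_j$ and $b_j$. Together with the $\psi_j^*$ they form the required chain.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main2}}\label{ss:tri}
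It suffices to prove (i)--(iv) when $A$ is a polytope $Q=|K_0|$. Indeed, in general we choose a triangulated polytope $Q\supset A$, extend $f$ to $Q$, add $A$ to $\EE$, and restrict $h$ to the subcomplex $h^{-1}(A)$. If $A$ is given as the polyhedron of a complex, we choose the triangulation of $Q$ to contain a subdivision of that complex.

We argue by induction on $n$. The case $n=0$ is trivial.

\step{I}{Choice of the projection} Extend $f$ to a continuous definable map on $\R^n$ and put $F(p):=(p,f(p))$. Choose $R$ with $Q\subset\{\|p\|\le R\}$. Let $S$ be the union of the simplices of $K_0$ of dimension $<n$. Take $\varrho$ and $Z$ as in \S\ref{ss:chain}, with $Z$ containing $S$ and the boundary in $\R^n$ of each $E\in\EE$. By (D1) we may assume that $Z$ meets vertical lines in finite sets.

Let $Q'\subset\R^{n-1}$ be the projection of $Q$, and write $Q=\{x\in Q',\ \zeta_-(x)\le y\le\zeta_+(x)\}$. By Proposition \ref{prop:chain} and truncation, there is a continuous chain $\psi_1,\dots,\psi_J$ over $Q'$ from $\zeta_-$ to $\zeta_+$. Put
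\[
\xi_0:=\zeta_-,\qquad\xi_j:=\psi_j(\cdot,1),\qquad G_j(x,u):=F(x,\psi_j(x,u)).
\]
The graphs of the $\xi_j$ cover $Z\cap Q$.

Each simplex $\Delta\in K_0$ of dimension $<n$ is the graph of an affine function $\zeta_\Delta$ over its projection $\Delta'$. Choose a triangulation $K_0'$ of $Q'$ in which every $\Delta'$ is a union of simplices. Over an open simplex of $K_0'$, any two of the functions $\zeta_\Delta$ defined there are either identical or nowhere equal. Their graphs, and the bands between consecutive ones, each lie in a single open simplex of $K_0$.

\step{II}{Triangulation of the base} Let $g_j^*$ be given by Lemma \ref{lem:control} for $G_j$. For a large constant $C$, define a continuous function $\beta_j\ge0$ on $Q'$ by
\begin{equation}\label{eq:osc}
\max_{u\in I}\|G_j(x,u)-G_j(x,0)\|=C\ee(\beta_j(x)^2).
\end{equation}
Its zero set is $\{\xi_{j-1}=\xi_j\}$. Let $\EE'$ be the finite family formed by:
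\begin{itemize}
\item the sets $\{\xi_{j-1}=\xi_j\}$;
\item the sets $\{x:\ (x,\xi_j(x))\in E\}$ for $E\in\EE\cup K_0$;
\item the cells of an analytic cell decomposition of $Q'$ on which the $\xi_j$, and the maps $g$ that appear in \eqref{eq:reg} for the $G_j$, are analytic.
\end{itemize}
Apply the induction hypothesis to $K_0'$, the map $(g_j^*,\beta_j)_j$ and $\EE'$. We get a homeomorphism $h':Q'\to Q'$ and a subdivision $K'$ of $K_0'$. Replace $K'$ by its barycentric subdivision. By Lemma \ref{lem:control}, each $G_j(h'(w),u)$ is $\CC^\infty$ on $Q'\times I$.

\step{III}{Piecewise linear walls} By (iv), $w$ and $h'(w)$ always lie in the same open simplex of $K_0'$. So for each vertex $w$ of $K'$ there is an increasing homeomorphism $\lambda_w$ of $\R$ with $\lambda_w(\zeta_\Delta(h'(w)))=\zeta_\Delta(w)$ whenever $w\in\Delta'$. Let $\eta_j:Q'\to\R$ be the function that is affine on each simplex of $K'$ and satisfies $\eta_j(w)=\lambda_w(\xi_j(h'(w)))$ at the vertices. Then
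\[
\zeta_-=\eta_0\le\eta_1\le\dots\le\eta_J=\zeta_+.
\]

Put $d_j:=\eta_j-\eta_{j-1}$. The set $\{\xi_{j-1}\circ h'=\xi_j\circ h'\}$ is a subcomplex of $K'$. It is full, because we subdivided barycentrically, and its vertices are exactly those where $d_j=0$. Hence it equals $\{d_j=0\}$. The Lipschitz function $\beta_j\circ h'$ vanishes there and $d_j$ is affine on each simplex, so
\begin{equation}\label{eq:lip}
\beta_j\circ h'\le C_1d_j\quad\text{on }Q'\text{ for some constant }C_1.
\end{equation}

We claim: \emph{if $w_0\in\Delta'$, there is $j$ with $\xi_j(h'(w_0))=\zeta_\Delta(h'(w_0))$ and $\eta_j(w_0)=\zeta_\Delta(w_0)$.} As $\Delta\subset Z\cap Q$, some $j$ satisfies the first equality. Let $\sigma\in K'$ be the simplex with $w_0\in\sigma^0$. By the choice of $\EE'$ and continuity, $\xi_j\circ h'=\zeta_\Delta\circ h'$ on $\sigma$. So $\eta_j=\zeta_\Delta$ at the vertices of $\sigma$, and hence on $\sigma$.

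\step{IV}{Smooth coordinates between the walls} A continuous piecewise affine function on a polytope is a maximum of minima of finitely many affine functions \cite{Ov}. Applying this to $\eta_{j-1}$, we write
\[
y-\eta_{j-1}(w)=\min_i\max_k\ell_{ik}(w,y),
\]
with $\ell_{ik}$ affine and $\partial_y\ell_{ik}=1$. Put $e_j^+:=\prod_i\sum_k\ee(\ell_{ik})$. This is a definable $\CC^\infty$ function. On $Q$ it is positive exactly where $y>\eta_{j-1}(w)$, and there $\partial_ye_j^+>0$. Moreover $e_j^+\ge\ee(y-\eta_{j-1}(w))^M$ for a large integer $M$.

In the same way we construct $e_j^-$ from $\eta_j(w)-y$, with $\partial_ye_j^-<0$ where $e_j^->0$. Put $e_j:=e_j^++e_j^-$. Then
\begin{equation}\label{eq:lower}
e_j(w,y)\ge\ee(d_j(w)/2)^M\quad\text{on }Q.
\end{equation}
On $Q\cap\{e_j>0\}$ define $u_j:=e_j^+/e_j$. This function equals $0$ for $y\le\eta_{j-1}(w)$ and $1$ for $y\ge\eta_j(w)$, and $\partial_yu_j>0$ in between.

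\step{V}{The homeomorphism} Define $h:Q\to Q$ by
\[
h(w,y):=\begin{cases}
\big(h'(w),\psi_j(h'(w),u_j(w,y))\big)&\text{if }\eta_{j-1}(w)<y<\eta_j(w),\\
\big(h'(w),\xi_j(h'(w))\big)&\text{if }y=\eta_j(w).
\end{cases}
\]
By Step III, $h$ is a well-defined definable bijection, increasing on each vertical segment.

We claim: \emph{$F\circ h$ is $\CC^\infty$ on $Q$.} Put
\[
H_j(w,y):=G_j(h'(w),u_j(w,y))-G_j(h'(w),0)
\]
where $e_j>0$, and $H_j:=0$ where $e_j=0$. Note that $H_j=0$ whenever $d_j(w)=0$. As $G_j(\cdot,1)=G_{j+1}(\cdot,0)$, a telescoping sum gives
\[
F(h(w,y))=G_1(h'(w),0)+\sum_{j=1}^JH_j(w,y).
\]
The first term is $\CC^\infty$ by Step II. The map $H_j$ is $\CC^\infty$ on $Q\cap\{e_j>0\}$, and each of its derivatives is bounded there by a constant times a power of $1/e_j$. Where $d_j>0$, \eqref{eq:osc}, \eqref{eq:lip} and \eqref{eq:lower} give, for every $N$,
\[
\|H_j\|\le C\exp\Big(-\frac1{C_1^2d_j^2}\Big)\le C_N\exp\Big(-\frac{2MN}{d_j}\Big)\le C_Ne_j^N.
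\]
So $H_j$ is continuous, and Lemma \ref{lem:flat} with $\beta:=e_j$ shows that it is $\CC^\infty$. This proves the claim.

Thus $h$ and $f\circ h$ are $\CC^\infty$, which is (i). Being a continuous bijection of a compact set, $h$ is a homeomorphism.

\step{VI}{The complex} The graphs of the $\eta_j$ and the bands between them, taken over the open simplices of $K'$, form a finite partition of $Q$ into semilinear sets. Choose a subdivision $K$ of $K_0$ that is compatible with this partition and with the signs of all the affine functions used in Step IV.

The map $h$ is an immersion on each graph and each band, because $h'$ is an immersion on open simplices and $\partial_u\psi_j\cdot\partial_yu_j>0$ on bands. On an open simplex of $K$ that lies in the $j$th band, $u_j$ is analytic. By \eqref{eq:reg} and the choice of $\EE'$, $h$ is therefore analytic on every open simplex of $K$. This proves (ii).

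Let $E\in\EE$. The image of a band is connected and misses $Z$, so it is contained in $E$ or disjoint from $E$. The same alternative holds for the image of a graph, by the choice of $\EE'$. This proves (iii).

Finally, by the claim in Step III, $h(w,\zeta_\Delta(w))=(h'(w),\zeta_\Delta(h'(w)))$ for $w\in\Delta'$. So $h$ preserves the graphs and bands described at the end of Step I, and hence every simplex of $K_0$. This proves (iv). \qed

\subsection{Proof of Theorem \ref{thm:main1}}\label{ss:loc}
Let $Y\subset\R^n$ be locally compact and locally definable. By Theorem \ref{thm:FG}, we only have to construct a weak $\CC^\infty$ triangulation of $Y$.

\step{I}{Compact pieces} Each point of $Y$ has a compact definable neighborhood in $Y$. So $Y=\bigcup_{i\ge0}D_i$, with $D_i$ compact and definable, $D_0=\varnothing$ and $D_i\subset\Int_Y(D_{i+1})$. For $i\ge1$ put $A_i:=D_i\setminus\Int_Y(D_{i-1})$ and $C_i:=A_i\cap A_{i+1}$, and put $C_0:=\varnothing$. The $A_i$ form a locally finite covering of $Y$ by compact definable sets, and $A_i\cap A_j=\varnothing$ if $|i-j|\ge2$.

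Theorem \ref{thm:main2} gives $\CC^\infty$ triangulations $h_i:|K_i|\to A_i$ compatible with $C_{i-1}$ and $C_i$. After a barycentric subdivision, $h_i^{-1}(C_{i-1}\sqcup C_i)$ is a full subcomplex $T_i$ of $K_i$.

Apply Theorem \ref{thm:main2} again to $C_i$, the map $(h_i^{-1},h_{i+1}^{-1})$, and the traces on $C_i$ of the images of the simplices of $K_i$ and $K_{i+1}$. We get triangulations $k_i:|N_i|\to C_i$, and we put $N_0:=\varnothing$. The homeomorphism
\[
\lambda_i:=h_i^{-1}\circ(k_{i-1}\sqcup k_i):|N_{i-1}|\sqcup|N_i|\to|T_i|
\]
is $\CC^\infty$ on each simplex, and the preimage of each simplex of $T_i$ is a subcomplex.

\step{II}{Matching the triangulations} As $T_i$ is full, each simplex of $K_i$ is a join $\sigma*\tau$ with $\sigma\in T_i$ and $\tau\cap|T_i|=\varnothing$, where either factor may be empty. Let $L_i$ be the abstract complex formed by the joins $\alpha*\tau$, where $\alpha\in N_{i-1}\sqcup N_i$ (possibly empty) and $\lambda_i(\alpha)\subset\sigma$ for some such $\sigma*\tau\in K_i$.

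The function $\epsilon(t):=\ee(t)/(\ee(t)+\ee(1-t))$ is a $\CC^\infty$ homeomorphism of $I$. The formula
\[
\Lambda_i\big((1-t)a+tb\big):=(1-\epsilon(t))\lambda_i(a)+\epsilon(t)b\qquad(a\in\alpha,\ b\in\tau,\ t\in I)
\]
defines a homeomorphism $\Lambda_i:|L_i|\to|K_i|$ that extends $\lambda_i$. If one factor of $\alpha*\tau$ is empty, $\Lambda_i$ is $\lambda_i$ or the identity on it. Otherwise $t$, $(1-t)a$ and $tb$ are affine functions on $\alpha*\tau$. Lemma \ref{lem:flat} then applies to the first summand with $\beta=1-t$ and to the second with $\beta=t$. So $\Lambda_i$ is $\CC^\infty$ on each closed simplex.

\step{III}{Gluing} Both $h_i\circ\Lambda_i$ and $h_{i+1}\circ\Lambda_{i+1}$ restrict to $k_i$ on $|N_i|$. Gluing the complexes $L_i$ along the $N_i$ gives a countable locally finite complex $L$ of dimension $\le n$, which can be realized in $\R^{2n+1}$ \cite[Thm.3.2.9]{Sp}. The maps $h_i\circ\Lambda_i$ define a bijection $|L|\to Y$. It is a homeomorphism because the closed coverings $\{|L_i|\}_i$ and $\{A_i\}_i$ are locally finite. It is $\CC^\infty$ on each closed simplex, as required. \qed

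\end{document}
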